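\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}
\usepackage[margin=2.7cm]{geometry}

\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\lh}{lh}
\newcommand{\Mk}{\mathcal{M}_\kappa}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\dfr}{\mathfrak{d}}
\newcommand{\Por}{\mathbb{P}}
\newcommand{\Qor}{\mathbb{Q}}
\newcommand{\Bor}{\mathbb{B}}
\newcommand{\Aor}{\mathbb{A}}
\newcommand{\Lor}{\mathbb{L}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\res}{{\upharpoonright}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainlemma}[theorem]{Main Lemma}
\newtheorem{maintheorem}[theorem]{Main Theorem}
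\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{context}[theorem]{Context}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{Cicho\'n's maximum at an inaccessible cardinal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From a supercompact cardinal $\kappa$ we obtain, by ultrafilter limits in a
symmetric iteration, a model where $\kappa$ is inaccessible and
$\kappa^+<\bfr_\kappa(\in^*)<\bfr_\kappa<\non(\Mk)<\cov(\Mk)<\dfr_\kappa
<\dfr_\kappa(\in^*)<2^\kappa$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\kappa$ be strongly inaccessible, and give $\kappa^\kappa$ the topology
generated by the initial segments of length ${<}\kappa$. How many nowhere dense
sets does it take to fill this space? How large must a set be if it is not a
union of $\kappa$ nowhere dense sets? If $\Mk$ is the ideal of all such unions,
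these two numbers are $\cov(\Mk)$ and $\non(\Mk)$. The additivity $\add(\Mk)$ and
the cofinality $\cof(\Mk)$ are defined as for any ideal.

The least sizes of an unbounded and of a dominating family in $\kappa^\kappa$,
under eventual domination, are called $\bfr_\kappa$ and $\dfr_\kappa$. The place of
the additivity and cofinality of measure is taken by localization numbers. A
\emph{slalom} is a function $\varphi$ on $\kappa$ with $\varphi(i)\subseteq\kappa$ and
$|\varphi(i)|\le2^{\max(|i|,\aleph_0)}$, and it \emph{localizes} $f$ if
$f(i)\in\varphi(i)$ for all large $i$. Then $\bfr_\kappa(\in^*)$ is the least size of
a family that no single slalom localizes, and $\dfr_\kappa(\in^*)$ is the least
number of slaloms needed to localize all functions. (These two cardinals depend on
the width of the slaloms. Width $|i|$ is treated in Remark~\ref{RemId}.)

Brendle, Brooke-Taylor, Friedman and Montoya \cite{BBFM} proved the inequalities
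in the \emph{higher Cicho\'n diagram}, which we draw as in \cite{vdV}:

\begin{center}
\begin{tikzpicture}[xscale=2.3,yscale=1.1]
\node (k) at (0.2,0) {$\kappa^+$};
\node (bl) at (1,0) {$\bfr_\kappa(\in^*)$};
\node (am) at (2,0) {$\add(\Mk)$};
\node (cm) at (3.1,0) {$\cov(\Mk)$};
\node (b) at (2,1) {$\bfr_\kappa$};
\node (d) at (3.1,1) {$\dfr_\kappa$};
\node (nm) at (2,2) {$\non(\Mk)$};
\node (fm) at (3.1,2) {$\cof(\Mk)$};
\node (dl) at (4.1,2) {$\dfr_\kappa(\in^*)$};
\node (c) at (4.9,2) {$2^\kappa$};
\foreach \x/\y in {k/bl,bl/am,am/cm,am/b,b/nm,b/d,cm/d,d/fm,nm/fm,fm/dl,dl/c}
  \draw[->] (\x) -- (\y);
\end{tikzpicture}
\end{center}

Since $\add(\Mk)=\min(\bfr_\kappa,\cov(\Mk))$ and
$\cof(\Mk)=\max(\dfr_\kappa,\non(\Mk))$, the diagram has room for at most eight
values.

For the classical diagram, Goldstern, Mej\'ia and Shelah \cite{GMS} separated the
left side, and this led to models with the largest possible number of values
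\cite{GKS,GKMS}, known as Cicho\'n's maximum. Much less has been published for
uncountable $\kappa$. Cummings and Shelah \cite{CS} control $\bfr_\kappa$,
$\dfr_\kappa$ and $2^\kappa$, and the models in \cite{BBFM} cut the diagram between
its columns. The hard part is to separate cardinals within a column. The survey
\cite{vdV}, which is devoted to this difficulty, records one such result for
inaccessible $\kappa$: Shelah's model of $\cov(\Mk)<\dfr_\kappa$, obtained from a
supercompact cardinal \cite{Sh945,Sh1126}.

We show that the higher diagram can attain its maximum. From one supercompact
cardinal $\kappa$ we get a model in which $\kappa$ is inaccessible and
\[
\kappa^+<\bfr_\kappa(\in^*)<\bfr_\kappa<\non(\Mk)<\cov(\Mk)<\dfr_\kappa
<\dfr_\kappa(\in^*)<2^\kappa .
\]
The six middle terms can be any weakly increasing sequence of regular cardinals
above $\kappa$; see Main Theorem~\ref{MainThm}.

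\section{Informal overview}

This section explains the plan and the origin of its ingredients. The proofs do
not depend on it.

\subsection{Increasing the cardinals on the left}
Each of $\bfr_\kappa(\in^*)$, $\bfr_\kappa$ and $\non(\Mk)$ is increased by a forcing
whose conditions consist of a stem and fewer than $\kappa$ functions, called
promises. Beyond the stem, the generic object has to localize, dominate, or differ
from each promise. To give the three cardinals the values
$\theta_1<\theta_2<\theta_3$, one iterates with supports of size ${<}\kappa$ and
allows an iterand of the $n$-th kind fewer than $\theta_n$ names as promises.
Bookkeeping and $\Delta$-system arguments then give all the required inequalities
except $\bfr_\kappa\le\theta_2$. The danger is that the eventually different
functions may produce a dominating function.

\subsection{Ultrafilter limits}
If $\dot y$ dominates too many Cohen functions, there are $\ell<\kappa$ and a
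$\Delta$-system $\langle p_k:k<\kappa\rangle$ with $p_k\Vdash\dot y(\ell)\ge k$. This
is absurd if some condition forces unboundedly many $p_k$ into the generic filter.
The key idea of \cite{GMS}, which extends a compactness argument of Miller
\cite{Mi}, is to find that condition as an ultrafilter limit of the promises on the
root. The limit is a legal promise because the submodel used by each eventually
different iterand is closed under the name of the ultrafilter.

In \cite{GMS} the ultrafilters are built along the iteration. Here they would
have to be $\kappa$-complete, and at a stage of cofinality $\omega$ there is no reason
why the earlier ultrafilters should have a common countably complete extension.

\subsection{Choosing the ultrafilter afterwards}
We therefore reverse the order. We first define an iteration $\Por$ that uses
\emph{all} small submodels of a certain form, and then fix a $\Por$-name $\dot U$
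for a normal measure. Many of the submodels are closed under $\dot U$, by a
L\"owenheim--Skolem argument. Names for measures were reflected in a similar way
in \cite{DS,BFFM}. Two problems remain.

First, $\dot U$ need not contain $\{k:p_k\in\dot G\}$. We handle this by taking
limits of different objects. For each $k$, and each way the generic could look
below $k$, we fix in advance an extension that decides the promises of $p_k$ below
$k$. The limits are formed from these decisions (Main Lemma~\ref{MainLemma}).
This has a precedent in the master condition argument of \cite{Sh945}.

Second, the root may contain coordinates whose submodels are not closed under
$\dot U$. We let a group act freely on these coordinates, and keep only the algebra
$\Bor$ of Boolean values fixed by the group. In arguments about $\Bor$-names, each
$p_k$ may be replaced by a translate, and this removes the bad coordinates from the
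root. Treating most coordinates as scaffolding for a complete subalgebra is an idea
from Shelah's corrected iterations \cite{Sh1126}, though we use no theorem from
that paper.

\subsection{The right side}
The algebra $\Bor$ separates the left side. To separate the right side as well we
intersect $\Bor$ with elementary submodels, following Goldstern, Kellner, Mej\'ia
and Shelah \cite{GKMS}.

\section{Background on relations and submodels}

Stronger conditions are smaller. By \emph{GCH above $\kappa$} we mean that
$2^\mu=\mu^+$ for all cardinals $\mu\ge\kappa$.

\begin{context}
Let $\kappa$ be inaccessible and $h(i)=2^{\max(|i|,\aleph_0)}$ for $i<\kappa$. Let
$Y_1$ be the set of slaloms and $Y_2=Y_3=\kappa^\kappa$. Let $\lhd_1,\lhd_2,\lhd_3$ be
the relations $\in$, $\le$, $\ne$. For $f\in\kappa^\kappa$ and $y\in Y_n$, write
$f\sqsubset_ny$, and say that $y$ \emph{bounds} $f$, if $f(i)\lhd_ny(i)$ for all
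sufficiently large $i<\kappa$. Let $\bfr_n$ be the least size of a subset of
$\kappa^\kappa$ with no common bound in $Y_n$, and $\dfr_n$ the least size of a subset
of $Y_n$ containing a bound for each $f\in\kappa^\kappa$.
\end{context}

Thus $(\bfr_1,\dfr_1)=(\bfr_\kappa(\in^*),\dfr_\kappa(\in^*))$ and
$(\bfr_2,\dfr_2)=(\bfr_\kappa,\dfr_\kappa)$.

\begin{fact}\label{FactChar}
Let $\kappa$ be inaccessible. Then $\bfr_3=\non(\Mk)$ and $\dfr_3=\cov(\Mk)$
\cite{BHZ,Lan}. Also $\add(\Mk)=\min(\bfr_\kappa,\cov(\Mk))$ and
$\cof(\Mk)=\max(\dfr_\kappa,\non(\Mk))$ \cite{BBFM}. See also \cite[Section~2]{vdV}.
\end{fact}

Let $\Bor$ be a $\kappa^+$-cc complete Boolean algebra that adds no sequences of
ordinals of length ${<}\kappa$. Such an algebra preserves $V_\kappa$, the function
$h$, and all cofinalities. We identify a $\Bor$-name $\dot y$ for a function from
$\kappa$ to $V_\kappa$ with its table of Boolean values $\|\dot y(i)=x\|$. This table
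has size $\kappa$.

\begin{definition}
Such a $\Bor$ is \emph{$(\theta_1,\theta_2,\theta_3,\lambda)$-layered} if
$|\Bor|=\lambda$ and there are names $\dot c_\alpha$ ($\alpha<\lambda$) for pairwise
distinct members of $\kappa^\kappa$ such that, for $n=1,2,3$:
\begin{itemize}
\item[(B$_n$)] For any set of fewer than $\theta_n$ names for members of
$\kappa^\kappa$, some name for a member of $Y_n$ is forced to bound them all.
\item[(U$_n$)] If $\dot y$ is a name for a member of $Y_n$, then
$\{\alpha<\lambda:\|\dot c_\alpha\sqsubset_n\dot y\|>0\}$ has size ${<}\theta_n$.
\end{itemize}
\end{definition}

The next lemma is the method of \cite{GKMS}; see also \cite{CM}. We prove it
because those papers deal with $\omega^\omega$.

\begin{lemma}\label{LemSub}
Assume GCH above $\kappa$. Let
\[
\kappa^+\le\lambda^b_1\le\lambda^b_2\le\lambda^b_3\le\lambda^d_3\le\lambda^d_2
\le\lambda^d_1\le\lambda_c \tag{$*$}
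\]
be cardinals, where all $\lambda^b_n,\lambda^d_n$ are regular and
$\cf(\lambda_c)>\kappa$. Put $\nu_0=\lambda_c$ and $\nu_{j+1}=\nu_j^+$. If $\Bor$ is
$(\nu_2,\nu_4,\nu_6,\nu_7)$-layered, then some complete subalgebra of $\Bor$ forces
$2^\kappa=\lambda_c$ and, for $n=1,2,3$, $\bfr_n=\lambda^b_n$ and
$\dfr_n=\lambda^d_n$.
\end{lemma}

\begin{proof}
Let $\lambda=\nu_7$, $\rho_{2n-1}=\lambda^b_n$ and $\rho_{2n}=\lambda^d_n$. List the
names for members of $\kappa^\kappa$ as $\langle\dot f_\alpha:\alpha<\lambda\rangle$. Fix
a large regular $\chi$ and a well-order $<_\chi$ of $H(\chi)$. In this proof a
\emph{model} is an elementary submodel of $(H(\chi),\in,<_\chi)$ that contains $\Bor$,
$\langle\dot f_\alpha\rangle$, $\langle\dot c_\alpha\rangle$ and the cardinals above. An
intersection of models is a model.

For $j=6,5,\dots,1$, in this order, choose an increasing chain of models
$\langle N_{j,\xi}:\xi<\rho_j\rangle$ such that
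\begin{itemize}
\item $|N_{j,\xi}|=\nu_j\subseteq N_{j,\xi}$, and $N_{j,\xi}$ is closed under sequences
of length ${<}\nu_j$;
\item $N_{j,\xi}\in N_{j,\xi+1}$, and the chains with indices $j'>j$ belong to
$N_{j,0}$.
\end{itemize}
Let $N_j=\bigcup_\xi N_{j,\xi}$. Let $N_0$ be a model closed under $\kappa$-sequences,
with $|N_0|=\nu_0\subseteq N_0$, that contains all six chains. Put
$N=\bigcap_{j\le6}N_j$ and $\Aor=\Bor\cap N$.

The model $N$ is closed under $\kappa$-sequences. By the $\kappa^+$-cc, $\Aor$ is
therefore a complete subalgebra of $\Bor$, and the $\Aor$-names for functions from
$\kappa$ to $V_\kappa$ are exactly the $\Bor$-names of this kind that lie in $N$. There
are at most $\lambda_c$ of them, and they include $\dot c_\alpha$ for
$\alpha<\lambda_c$. So $\Aor$ forces $2^\kappa=\lambda_c$.

Fix $n$ and let $J=\{2n-1,\dots,6\}$. Then $\min_{j\in J}\rho_j=\lambda^b_n$ and
$\max_{j\in J}\rho_j=\lambda^d_n$. For $\eta\in\prod_{j\in J}\rho_j$ let
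\[
A_\eta=\lambda\cap\bigcap_{j\in J}N_{j,\eta(j)}.
\]
We have $|A_\eta|\le\nu_{2n-1}<\nu_{2n}$. Moreover $A_\eta\in N$. For $j>2n-1$ it
belongs to $N_{j,\eta(j)}$ by closure, and for $j\le2n-1$ it is definable from
elements of $N_j$. Conversely, every $A\in N\cap[\lambda]^{<\nu_{2n}}$ is a subset of
some $A_\eta$, since for $j\in J$, $A\in N_{j,\xi}$ implies $A\subseteq N_{j,\xi}$.

By (B$_n$) and elementarity there is $\dot y_\eta\in N$ that is forced to bound
$\dot f_\alpha$ for all $\alpha\in A_\eta$. Any fewer than $\lambda^b_n$ elements of
$\lambda\cap N$ lie in a single $A_\eta$. Together with the $\kappa^+$-cc, this shows
that $\Aor$ forces $\bfr_n\ge\lambda^b_n$ and $\dfr_n\le\lambda^d_n$.

Now fix $j\in J$. For $\xi<\rho_j$ let $\alpha_\xi$ be the ordinal
$N_{j,\xi}\cap\nu_{j+1}$. It belongs to $N_{j'}$ for $j'>j$ because
$\nu_{j+1}\subseteq N_{j'}$, and for $j'\le j$ by definability. So $\alpha_\xi\in N$.
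As $\alpha_\xi\notin N_{j,\xi}$, we have $\alpha_\xi\notin A_\eta$ whenever
$\xi\ge\eta(j)$. If $\dot y\in N$ names a member of $Y_n$, then the set in (U$_n$)
belongs to $N$, so it is contained in some $A_\eta$. Hence, in the extension by
$\Aor$, each member of $Y_n$ bounds $c_{\alpha_\xi}$ for only boundedly many
$\xi<\rho_j$. It follows that $\bfr_n\le\rho_j\le\dfr_n$. Since $j\in J$ was
arbitrary, $\bfr_n\le\lambda^b_n$ and $\dfr_n\ge\lambda^d_n$.
\end{proof}

\section{Iteration frames}

We iterate along well-founded partial orders, as in \cite{CS}. Throughout this
section $\kappa$ is inaccessible.

For a poset $\Qor$, a \emph{$\Qor$-code} is a set
$\dot f\subseteq\Qor\times\kappa\times\kappa$ of size ${\le}\kappa$ such that, for each
$i<\kappa$, the set $\{p:\exists x\,(p,i,x)\in\dot f\}$ is predense, and $p\perp p'$
whenever $(p,i,x),(p',i,x')\in\dot f$ with $x\ne x'$. We read $\dot f$ as a name for a
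member of $\kappa^\kappa$, where $(p,i,x)\in\dot f$ says that $p\Vdash\dot f(i)=x$. If
$\Qor$ is $\kappa^+$-cc, then every name for a member of $\kappa^\kappa$ is forced to
equal a code.

\begin{definition}
A \emph{frame} is a set $L$ of \emph{nodes}, together with the following data for
each $t\in L$:
\begin{enumerate}[(i)]
\item an ordinal, the \emph{level} of $t$, and a \emph{type} $n_t\in\{1,2,3\}$;
\item a \emph{memory} $m_t\subseteq L$, consisting of nodes of smaller level, such
that $m_{t'}\subseteq m_t$ for $t'\in m_t$;
\item a set $\Fc_t$ of $\Por_{m_t}$-codes, which consists of all such codes if $n_t=3$.
\end{enumerate}
Here $D\subseteq L$ is \emph{initial} if $m_t\subseteq D$ for all $t\in D$, and the
posets $\Por_D$, for initial $D$, are defined by recursion on levels. A condition
$p\in\Por_D$ is a function with $\dom p\in[D]^{<\kappa}$ and values
$p(t)=(s^p_t,F^p_t)$. The \emph{stem} $s^p_t$ is a proper initial segment of a member
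of $Y_{n_t}$, and $F^p_t\in[\Fc_t]^{<\kappa}$ is the set of \emph{promises}. We require
\[
|F^p_t|\le h(\lh s^p_t)\quad\text{if }n_t=1. \tag{W}
\]
We let $q\le p$ if $\dom p\subseteq\dom q$ and, for all $t\in\dom p$, we have
$s^p_t\subseteq s^q_t$, $F^p_t\subseteq F^q_t$ and
\[
q\res m_t\Vdash_{\Por_{m_t}}\dot f(i)\lhd_{n_t}s^q_t(i)
\quad\text{for }\dot f\in F^p_t\text{ and }\lh s^p_t\le i<\lh s^q_t. \tag{O}
\]
We write $\Por$ for $\Por_L$.
\end{definition}

Restriction to an initial set preserves the order, and transitivity follows by
induction on levels. A condition is \emph{$\delta$-long} if all its stems have length
at least $\delta$. If $\Dc$ is a set of conditions whose stems at each node are
pairwise comparable, then $\bigsqcup\Dc$ is obtained by taking, at each node, the
union of the stems and the union of the sets of promises. For $|\Dc|<\kappa$ this is
a condition exactly when it satisfies (W).

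\begin{lemma}\label{LemBasic}
Let $D$ be initial.
\begin{enumerate}[(a)]
\item If $p\in\Por$, $r\in\Por_D$ and $r\le p\res D$, then $r\cup p\res(L\setminus D)$
extends $r$ and $p$. Hence $\Por_D$ is a complete suborder of $\Por$, and if $p$
decides a value of a $\Por_D$-code, then so does $p\res D$.
\item If $\Dc\subseteq\Por$ is directed, $|\Dc|<\kappa$, and $\bigsqcup\Dc$ satisfies
\textup{(W)}, then $\bigsqcup\Dc$ is a lower bound of $\Dc$. Moreover, \textup{(W)}
holds at $t$ if the members of $\Dc$ that are defined at $t$ all agree there, or if
one of them has a stem of length ${\ge}|\Dc|$ there.
\item For each $\delta<\kappa$, the $\delta$-long conditions are dense in $\Por_D$.
The poset $\Por_D$ is ${<}\kappa$-strategically closed, that is,
$\delta$-strategically closed for each $\delta<\kappa$.
\item If $|\Dc|<\kappa$, the members of $\Dc$ have equal stems wherever their domains
meet, and $\bigsqcup\Dc$ satisfies \textup{(W)}, then $\bigsqcup\Dc$ is a lower bound
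of $\Dc$. The poset $\Por$ is $\kappa^+$-cc.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At nodes of $D$, clause (O) is inherited from $r\le p\res D$. At the other nodes
no stem has grown.

(b) Let $q=\bigsqcup\Dc$. We check (O) at $t$, for all $p\in\Dc$, by induction on the
level of $t$. Given $p$ and $\lh s^p_t\le i<\lh s^q_t$, choose $p'\le p$ in $\Dc$ with
$i<\lh s^{p'}_t$. Then $p'\res m_t$ forces the required statement, and
$q\res m_t\le p'\res m_t$ by induction. The last sentence of (b) holds because $h$ is
monotone and $h(i)$ is an infinite cardinal ${\ge}|i|$.

(c) By (b), a decreasing sequence of $\delta$-long conditions of length ${\le}\delta$
has a lower bound. So strategic closure follows from density. We prove density by
induction on the least strict upper bound of the levels in $D$.

Let $p\in\Por_D$. We may assume that $\delta$ is an infinite cardinal
${\ge}|\dom p|$. List $\dom p$ as $\langle t_\xi:\xi<\xi^*\rangle$, without repetitions
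and with nondecreasing levels. We build a decreasing sequence
$\langle p_\xi:\xi\le\xi^*\rangle$ with $p_0=p$, such that $p_\xi$ agrees with $p$ at
$t_\eta$ for $\eta\ge\xi$ and all its other stems have length ${\ge}\delta$. At limits
we use (b).

Given $p_\xi$, let $t=t_\xi$. By induction there is a $\delta$-long
$r\le p_\xi\res m_t$ in $\Por_{m_t}$ that decides $\dot f\res\delta$ for all
$\dot f\in F^p_t$. Replace $p_\xi\res m_t$ by $r$. This affects no $t_\eta$ with
$\eta\ge\xi$. If the stem at $t$ is shorter than $\delta$, prolong it to length
$\delta$ as follows. For $n_t=1$, its value at $i$ is the set of decided values
$\dot f(i)$, which is small enough by (W). Otherwise it is an ordinal above these
values. The result is $p_{\xi+1}$.

(d) No stem grows, so (O) is vacuous. The chain condition follows from the
$\Delta$-system lemma, since there are only $\kappa$ stems and (W) survives the union
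of two sets of promises.
\end{proof}

A generic filter $G\subseteq\Por$ yields
$g_t=\bigcup\{s^p_t:p\in G,\ t\in\dom p\}\in Y_{n_t}$ for each node $t$. If $p\in G$,
$t\in\dom p$ and $\dot f\in F^p_t$, then $\dot f^G(i)\lhd_{n_t}g_t(i)$ for all
$i\ge\lh s^p_t$. By density, $g_t$ bounds $\dot f^G$ for every $\dot f\in\Fc_t$.

The next lemma makes decisions in many scenarios at once, in such a way that what is
done on an initial set depends only on the scenario on that set. Let $X$ be a set of
conditions. Call a family of conditions $\langle b_a:a\in X\rangle$ \emph{coherent} if
$a\res D=a'\res D$ implies $b_a\res D=b_{a'}\res D$, for all $a,a'\in X$ and all
initial $D$.

\begin{lemma}\label{LemCoh}
Let $|X|<\kappa$, let $\langle b_a:a\in X\rangle$ be coherent, and let $O\subseteq\Por$
be dense open. Then there is a coherent family $\langle r_a:a\in X\rangle$ with
$r_a\le b_a$ and $r_a\in O$ for all $a\in X$.
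\end{lemma}

\begin{proof}
Assume $X\ne\emptyset$ and write $X=\{a_\xi:\xi<\delta\}$, where $\delta<\kappa$ is an
infinite cardinal. We define coherent families $\langle b^\xi_a:a\in X\rangle$ for
$\xi\le\delta$, decreasing in $\xi$, with $b^0_a=b_a$.

At step $\xi$ choose a $\delta$-long $r\le b^\xi_{a_\xi}$ in $O$. For $a\in X$ let $D_a$
be the largest initial set such that $a\res D_a=a_\xi\res D_a$, and put
\[
b^{\xi+1}_a=r\res D_a\ \cup\ b^\xi_a\res(L\setminus D_a).
\]
By coherence $r\res D_a\le b^\xi_a\res D_a$, so $b^{\xi+1}_a\le b^\xi_a$ by
Lemma~\ref{LemBasic}(a). Also $b^{\xi+1}_{a_\xi}=r$. If $D$ is initial and
$a\res D=a'\res D$, then $D\cap D_a=D\cap D_{a'}$. So the new family is coherent.

At a limit $\xi$ put $b^\xi_a=\bigsqcup_{\eta<\xi}b^\eta_a$. A coordinate that has ever
been changed has a stem of length ${\ge}\delta$, so Lemma~\ref{LemBasic}(b) applies.
Coherence passes to these unions. Finally let $r_a=b^\delta_a$.
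\end{proof}

For the rest of the section, assume that $\dot U$ is a $\Por$-name for a normal
measure on $\kappa$. The following notion is the counterpart of the closure
requirement of \cite{GMS}.

\begin{definition}
An initial set $D$ is \emph{measured} if some $\Por_D$-name is forced by $\Por$ to
equal $\dot U\cap V[\dot G\cap\Por_D]$.
\end{definition}

\begin{mainlemma}\label{MainLemma}
Let $\langle p_k:k<\kappa\rangle$ be conditions whose domains form a $\Delta$-system with
root $R$. Suppose that $R$ is the disjoint union of $R_0$ and $R_1$, that $w<\kappa$
is an infinite cardinal, and that:
\begin{enumerate}[(i)]
\item for $t\in R$, the stem $s^{p_k}_t=s_t$ does not depend on $k$;
\item for $t\in R_0$, the set $F^{p_k}_t=F_t$ does not depend on $k$;
\item for $t\in R_1$, we have $n_t=3$, $m_t$ is measured, and $|F^{p_k}_t|\le w$ for
all $k$.
\end{enumerate}
Then some condition forces that $\{k<\kappa:p_k\in\dot G\}$ is unbounded in $\kappa$.
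\end{mainlemma}

\begin{proof}
After adding a promise where necessary, we can write
$F^{p_k}_t=\{\dot f_{t,\iota,k}:\iota<w\}$ for $t\in R_1$. Suppose that the conclusion
fails. Then the set
\[
E=\{r\in\Por:r\perp p_k\text{ for all sufficiently large }k\}
\]
is dense.

\smallskip
\emph{Step 1: scenarios.}
For a large regular $\chi$, let $\langle N_k:k<\kappa\rangle$ be a continuous increasing
chain of elementary submodels of $H(\chi)$ of size ${<}\kappa$, with $k\subseteq N_k$,
such that $N_0$ contains $\kappa$, the frame, $\Por$ and
$\langle p_k:k<\kappa\rangle$. Let $C$ be a club of cardinals $k$ with
$N_k\cap\kappa=k=|N_k|$.

Fix $k\in C$. Every element of $N_k$ of size ${<}\kappa$ is a subset of $N_k$. In
particular $R\subseteq N_k$, $\lh s_t<k$ for $t\in R$, and $F_t\subseteq N_k$ for
$t\in R_0$. On the other hand, $N_k$ is disjoint from $\dom p_k\setminus R$, because $k$
is definable from each node in that set.

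Let $X_k$ be the set of conditions $a$ with domain $L\cap N_k$ such that each stem of
$a$ is a sequence of length $k$ of elements of $N_k$, and each promise of $a$ belongs
to $N_k$. Then $|X_k|\le2^k<\kappa$. For $a\in X_k$ define a condition $b_{k,a}\le a$,
with domain $\dom a\cup\dom p_k$, by
\[
b_{k,a}(t)=
\begin{cases}
(s^a_t,\ F^a_t\cup F^{p_k}_t)&\text{if }t\in R,\\
a(t)&\text{if }t\in\dom a\setminus R,\\
p_k(t)&\text{if }t\in\dom p_k\setminus R.
\end{cases}
\]
The family $\langle b_{k,a}:a\in X_k\rangle$ is coherent. By Lemmas~\ref{LemBasic}(c)
and~\ref{LemCoh} there is a coherent family of conditions $r_{k,a}\le b_{k,a}$, each of
which decides $\dot f_{t,\iota,k}\res k$ for all $t\in R_1$ and $\iota<w$. We fix these
families in $V$, for all $k\in C$.

\smallskip
\emph{Step 2: the limit condition.}
Let $t\in R_1$ and $\iota<w$. Given a generic $G\subseteq\Por$, define
$e_{t,\iota,k}\in\kappa^k$ for $k\in C$ as follows. If some $a\in X_k$ satisfies
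\begin{equation}\label{EqLocal}
a\res m_t=\bigsqcup(G\cap\Por_{m_t}\cap N_k),
\end{equation}
then $e_{t,\iota,k}$ is the value that $r_{k,a}$ forces for
$\dot f_{t,\iota,k}\res k$. This does not depend on the choice of $a$: the value is
already forced by $r_{k,a}\res m_t$, which by coherence depends only on $a\res m_t$.
If there is no such $a$, then $e_{t,\iota,k}$ is constantly $0$. Now put
\[
e_{t,\iota}(i)=x\quad\text{if}\quad
\{k\in C:k>i\text{ and }e_{t,\iota,k}(i)=x\}\in\dot U^G,
\]
and $e_{t,\iota}(i)=0$ if there is no such $x$.

The sequence $\langle e_{t,\iota,k}:k\in C\rangle$ is defined from $G\cap\Por_{m_t}$ and
parameters in $V$. Since $m_t$ is measured, the same is true of $e_{t,\iota}$. So there
is a $\Por_{m_t}$-code $\dot e_{t,\iota}$ for it, and this code belongs to $\Fc_t$
because $n_t=3$. Let $q$ be the condition with domain $R$ given by
\[
q(t)=(s_t,F_t)\ \text{ for }t\in R_0,\qquad
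q(t)=(s_t,\{\dot e_{t,\iota}:\iota<w\})\ \text{ for }t\in R_1.
\]

\smallskip
\emph{Step 3: choosing $k$.}
Let $G$ be generic with $q\in G$, and let $U=\dot U^G$. By the $\kappa^+$-cc, $G$ meets
each dense set in $\bigcup_kN_k$ at a point of $\bigcup_kN_k$. So in $V[G]$ there are
club many $k\in C$ such that
\begin{equation}\label{EqGen}
G\cap N_k\text{ meets every dense subset of $\Por$ that belongs to }N_k.
\end{equation}
For $t\in R_1$, $\iota<w$ and $i\ge\lh s_t$ we have $g_t(i)\ne e_{t,\iota}(i)$, since
$q\in G$. Hence $g_t(i)\ne e_{t,\iota,k}(i)$ for $U$-almost all $k$. As $U$ is
$\kappa$-complete and normal, $U$-almost all $k$ satisfy
\begin{equation}\label{EqAvoid}
g_t(i)\ne e_{t,\iota,k}(i)\quad\text{for all }t\in R_1,\ \iota<w
\text{ and }\lh s_t\le i<k.
\end{equation}
Fix $k\in C$ that satisfies \eqref{EqGen} and \eqref{EqAvoid}.

The set $G\cap N_k$ belongs to $V$ by Lemma~\ref{LemBasic}(c), and it is directed by
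\eqref{EqGen}. Let $a=\bigsqcup(G\cap N_k)$. By \eqref{EqGen}, $a$ has domain $L\cap N_k$
and stems $g_t\res k$. Its promises lie in $N_k$, so (W) holds. Thus $a\in X_k$, and $a$
is a lower bound of $G\cap N_k$. For $t\in R_1$ we have $m_t\in N_k$, so $G\cap N_k$ is
closed under restriction to $m_t$. Therefore $a$ satisfies \eqref{EqLocal}.

\smallskip
\emph{Step 4: the contradiction.}
Let $r=r_{k,a}$. We claim that $r\le p_k$. We have $r\le b_{k,a}$, and
$s_t\subseteq g_t\res k$ for $t\in R$ because $q\in G$. So it only remains to check (O)
for $t\in R$ and $\lh s_t\le i<k$, where $s^r_t(i)=g_t(i)$.

If $t\in R_0$ and $\dot f\in F_t$, then by \eqref{EqGen} the condition $a$, and hence
$r$, forces $\dot f(i)$ to have the value $\dot f^G(i)$. Since $q\in G$, we have
$\dot f^G(i)\lhd_{n_t}g_t(i)$. If $t\in R_1$ and $\iota<w$, then $r$ forces
$\dot f_{t,\iota,k}(i)$ to have the value $e_{t,\iota,k}(i)$, which differs from $g_t(i)$
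by \eqref{EqAvoid}. In both cases $r\res m_t$ forces the same value, by
Lemma~\ref{LemBasic}(a). This proves the claim.

By \eqref{EqGen} there is $r'\in E\cap G\cap N_k$. By elementarity, the bound witnessing
$r'\in E$ can be taken below $k$, so $r'\perp p_k$. But $r\le a\le r'$ and $r\le p_k$.
\end{proof}

\section{A method to construct layered algebras}\label{SecConstr}

\subsection*{The ground model}
Let $V_0$ be a model of GCH in which $\kappa$ is supercompact. By Laver's theorem
\cite{Lav} there is $u\colon\kappa\to V_\kappa$ such that, for every $x$ and all
sufficiently large $\sigma$, some $\sigma$-supercompactness embedding $j$ with critical
point $\kappa$ has $j(u)(\kappa)=x$. Let $\Lor$ be the following Easton support iteration
of length $\kappa$. Suppose that $\alpha$ is inaccessible, $u[\alpha]\subseteq V_\alpha$,
and $u(\alpha)=(\dot\Qor,\sigma)$, where $\sigma$ is an ordinal and $\dot\Qor$ is an
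$\Lor_\alpha$-name for a ${<}\alpha$-strategically closed poset. Then we force with
$\dot\Qor$ at stage $\alpha$. All other stages are trivial.

Let $K$ be $\Lor$-generic and $V=V_0[K]$. The poset $\Lor$ is $\kappa$-cc and has size
$\kappa$. In $V$, $\kappa$ is inaccessible and GCH holds above $\kappa$. We work in $V$; in
particular, $h$ is computed there. Fix regular cardinals
$\kappa<\mu_1\le\mu_2\le\mu_3<\lambda$, put $\theta_n=\mu_n^+$, and fix a group $\Gamma$ of
size $\kappa$.

\subsection*{The frame}
By recursion on $\zeta<\lambda$, let the nodes of level $\zeta$ be all tuples
$t=(\zeta,n,m,\Fc,\tau)$ such that
\begin{itemize}
\item $n\in\{1,2,3\}$ and $\tau\in\Gamma$;
\item $m$ is an initial set of nodes of level ${<}\zeta$, and $|m|\le\mu_3$;
\item $\Fc$ is a set of at most $\mu_n$ many $\Por_m$-codes if $n\le2$, and is the set of
all $\Por_m$-codes if $n=3$.
\end{itemize}
We set $n_t=n$, $m_t=m$ and $\Fc_t=\Fc$. Since $\mu_3^\kappa=\mu_3$, induction shows that
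for initial $m$ of size ${\le}\mu_3$ there are at most $\mu_3$ conditions in $\Por_m$ and
at most $\mu_3$ many $\Por_m$-codes. So $|\Fc_t|\le\mu_{n_t}$ for every node $t$. Since
$\lambda^{\mu_3}=\lambda$, we have $|L|=|\Por|=\lambda$.

For $\alpha<\lambda$ let $t_\alpha=(\alpha,2,\emptyset,\emptyset,1_\Gamma)$ and
$\dot c_\alpha=\dot g_{t_\alpha}$. There are no promises at these nodes, so the
$\dot c_\alpha$ name pairwise distinct Cohen functions.

\begin{lemma}\label{LemMeas}
$\Por$ forces that $\kappa$ is measurable.
\end{lemma}

\begin{proof}
This is Laver's lifting argument; see \cite{Cum} for the general facts about lifting
and strategic closure. Only the master condition is specific to $\Por$.

Let $\dot\Por$ be an $\Lor$-name for $\Por$ that is forced to be
${<}\kappa$-strategically closed. Take a large $\sigma>2^\lambda$ and a
$\sigma$-supercompactness embedding $j\colon V_0\to M$ with
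$j(u)(\kappa)=(\dot\Por,\sigma)$. Then $j(\Lor)$ factors as $\Lor*\dot\Por*\dot\Tor$. It
has no nontrivial stage in $(\kappa,\sigma]$, so $\dot\Tor$ is forced to be
$(\sigma+1)$-strategically closed. Let $G$ be $\Por$-generic over $V$, and let $H$ be
$\Tor$-generic over $V[G]$. Then $j$ lifts to $j\colon V\to M'=M[K][G][H]$, and
$j\res\Por\in M'$.

In $M'$, the set $j[G]$ is a directed subset of $j(\Por)$ of size ${<}j(\kappa)$. The
union $\bigsqcup j[G]$ has domain $j[L]$. At $j(t)$ it has the stem $g_t$, of length
$\kappa$, and at most $|\lambda|$ promises. As $M'$ contains the sequence of distinct
functions $\langle c_\alpha:\alpha<\lambda\rangle$, it satisfies
$|\lambda|\le2^\kappa=j(h)(\kappa)$. So (W) holds, and by Lemma~\ref{LemBasic}(b), applied
in $M'$, the union is a lower bound of $j[G]$.

Forcing with $j(\Por)$ below this bound, we lift $j$ to $V[G]$. Let $U$ be the set of
$A\subseteq\kappa$ in $V[G]$ with $\kappa\in j(A)$. The model $M[K][G]$ is closed under
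$\sigma$-sequences in $V[G]$, so $\Tor*j(\dot\Por)$ is $(\sigma+1)$-strategically closed in
$V[G]$. Hence $U\in V[G]$, and $U$ is a normal measure there.
\end{proof}

Fix a $\Por$-name $\dot U$ for a normal measure on $\kappa$. This determines which initial
sets are measured.

\subsection*{The symmetries}
By recursion on levels we define an action of $\Gamma$ on $L$ that preserves levels and
types and satisfies $m_{\gamma t}=\gamma[m_t]$ and $\Fc_{\gamma t}=\gamma[\Fc_t]$. Along the
way, $\Gamma$ acts on conditions and codes by
\[
(\gamma p)(\gamma t)=(s^p_t,\gamma[F^p_t]),\qquad
\gamma\dot f=\{(\gamma p,i,x):(p,i,x)\in\dot f\}.
\]
Suppose that this has been done below level $\zeta$. Call $t=(\zeta,n,m,\Fc,\tau)$
\emph{central} if $\gamma[m]=m$ for all $\gamma\in\Gamma$ and either
\begin{itemize}
\item $n\le2$ and every code in $\Fc$ is fixed by every $\gamma\in\Gamma$, or
\item $n=3$ and $m$ is measured.
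\end{itemize}
Put $\gamma t=t$ if $t$ is central, and
$\gamma t=(\zeta,n,\gamma[m],\gamma[\Fc],\gamma\tau)$ otherwise.

In the second case $\gamma t$ is not central. Otherwise $\gamma[m]$ and $\gamma[\Fc]$ would
be $\Gamma$-invariant, hence equal to $m$ and $\Fc$, and centrality does not depend on the
last entry of a node. So we have defined an action. By induction, using (O), each
$\gamma$ is an automorphism of $\Por$. The action fixes the central nodes and, because of
the last entry, it is free on the others. The nodes $t_\alpha$ are central.

\begin{lemma}\label{LemClose}
Every set of at most $\mu_3$ nodes is contained in a measured $\Gamma$-invariant initial
set of size ${\le}\mu_3$.
\end{lemma}

\begin{proof}
For each $\Por$-code $\dot f$ fix a maximal antichain $A_{\dot f}$ of conditions that
decide whether $\{i:\dot f(i)=0\}\in\dot U$. Build an increasing sequence
$\langle D_\xi:\xi<\kappa^+\rangle$ of $\Gamma$-invariant initial sets of size ${\le}\mu_3$,
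starting with one that contains the given nodes, such that
$A_{\dot f}\subseteq\Por_{D_{\xi+1}}$ for every $\Por_{D_\xi}$-code $\dot f$. This is
possible because there are at most $\mu_3$ such codes, antichains and $\Gamma$ have size
${\le}\kappa$, and memories have size ${\le}\mu_3$.

Let $D=\bigcup_\xi D_\xi$. A $\Por_D$-code $\dot f$ has size ${\le}\kappa$, so it is a
$\Por_{D_\xi}$-code for some $\xi$, and hence $A_{\dot f}\subseteq\Por_D$. Every subset of
$\kappa$ in the extension by $\Por_D$ is the zero set of such a code. So these antichains
define a $\Por_D$-name for $\dot U\cap V[\dot G\cap\Por_D]$.
\end{proof}

The action extends to the Boolean completion of $\Por$. Let $\Bor$ be the set of elements
of the completion that are fixed by all $\gamma\in\Gamma$. This is a complete subalgebra.

\begin{theorem}\label{ThmLeft}
$\Bor$ is $(\theta_1,\theta_2,\theta_3,\lambda)$-layered.
\end{theorem}

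\begin{proof}
By Lemma~\ref{LemBasic}, $\Bor$ is $\kappa^+$-cc and adds no sequences of ordinals of
length ${<}\kappa$. If $t$ is central, the values $\|\dot g_t(i)=x\|$ are fixed by $\Gamma$,
so $\dot g_t$ is a $\Bor$-name. This applies to each $\dot c_\alpha$. Since
$\lambda^\kappa=\lambda$, it follows that $|\Bor|=\lambda$.

\smallskip
\emph{Proof of \textup{(B$_n$)}.}
Every $\Bor$-name $\dot f$ for a member of $\kappa^\kappa$ is forced to equal a $\Por$-code
that is fixed by $\Gamma$. To see this, write each $\|\dot f(i)=x\|$ as the supremum of at
most $\kappa$ conditions, and close this set of conditions under $\Gamma$.

So let $\Fc$ be a set of at most $\mu_n$ fixed codes. By Lemma~\ref{LemClose} there is a
measured $\Gamma$-invariant initial set $m$ of size ${\le}\mu_3$ such that all members of
$\Fc$ are $\Por_m$-codes. Choose $\zeta<\lambda$ above the levels in $m$. If $n=3$, enlarge
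$\Fc$ to the set of all $\Por_m$-codes. Then $t=(\zeta,n,m,\Fc,1_\Gamma)$ is a central node,
and $\dot g_t$ is the required bound.

\smallskip
\emph{Proof of \textup{(U$_n$)}.}
Suppose that the $\Bor$-name $\dot y$ is a counterexample. Then there is a set
$A\subseteq\lambda$ of size $\theta_n$ such that, for $\alpha\in A$, we can find
$q_\alpha\in\Por$ and $\ell_\alpha<\kappa$ with
\[
q_\alpha\Vdash\forall i\ge\ell_\alpha\ \big(\dot c_\alpha(i)\lhd_n\dot y(i)\big).
\]
After strengthening $q_\alpha$ and increasing $\ell_\alpha$, we may assume that
$t_\alpha\in\dom q_\alpha$ and that the stem there has length $\ell_\alpha$. Since
$\mu_n^{<\kappa}=\mu_n$, we can shrink $A$, keeping its size, so that:
\begin{enumerate}[(1)]
\item the sets $\dom q_\alpha$ form a $\Delta$-system with root $R$, and
$t_\alpha\notin R$;
\item $\ell_\alpha=\ell$ is constant, and all sets $F^{q_\alpha}_t$ have size at most some
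fixed infinite $w<\kappa$;
\item for $t\in R$, the stem $s^{q_\alpha}_t$ does not depend on $\alpha$;
\item for $t\in R$ with $n_t\le n$, the set $F^{q_\alpha}_t$ does not depend on $\alpha$.
\end{enumerate}
For (4) we use that $|\Fc_t|\le\mu_n$ when $n_t\le n$. For $x<\kappa$, let
$q^x_\alpha\le q_\alpha$ be the result of appending $x$ to the stem at $t_\alpha$. It has the
same domain as $q_\alpha$, agrees with $q_\alpha$ on $R$, and satisfies
\begin{equation}\label{EqValue}
q^x_\alpha\Vdash x\lhd_n\dot y(\ell).
\end{equation}
Choose distinct $\alpha_k\in A$ for $k<\kappa$.

\emph{Case $n=1$.} The conditions $q^k_{\alpha_k}$ for $k<h(\ell)^+$ have a common extension
by Lemma~\ref{LemBasic}(d), since (4) ensures (W). By \eqref{EqValue}, this extension
forces $|\dot y(\ell)|>h(\ell)$. But $\dot y$ names a slalom.

\emph{Case $n=3$.} By (3) and (4), $q_\alpha\res R$ does not depend on $\alpha$. Extend it to
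a condition $r$ that forces $\dot y(\ell)=x$ for some $x$. Choose $\alpha\in A$ such that
$\dom q_\alpha\setminus R$ is disjoint from $\dom r$. Then
$r\cup q^x_\alpha\res(L\setminus R)$ extends both $r$ and $q^x_\alpha$, contradicting
\eqref{EqValue}.

\emph{Case $n=2$.} By recursion on $k<\kappa$, choose $\gamma_k\in\Gamma$ and put
$p_k=\gamma_kq^k_{\alpha_k}$, in such a way that no noncentral node of $\dom p_k$ lies in
$\bigcup_{k'<k}\dom p_{k'}$. This is possible: the action on noncentral nodes is free, so
fewer than $\kappa$ elements of $\Gamma$ are excluded.

The sets $\dom p_k$ form a $\Delta$-system whose root consists of the central nodes of $R$.
Let $R_0$ be the set of those of type ${\le}2$, and $R_1$ the set of those of type $3$. The
stems on the root have not changed. The promises at nodes of $R_0$ are fixed by $\Gamma$, so
by (4) they do not depend on $k$. The nodes of $R_1$ have measured memories and carry at
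most $w$ promises. By Main Lemma~\ref{MainLemma}, some condition forces that
$p_k\in\dot G$ for unboundedly many $k$.

However, $\|k\le\dot y(\ell)\|$ belongs to $\Bor$, so it is fixed by $\gamma_k$. Hence
\eqref{EqValue} gives $p_k\Vdash k\le\dot y(\ell)$ for every $k$. This contradicts
$\dot y(\ell)<\kappa$.
\end{proof}

\section{Proof of the main result}

\begin{maintheorem}\label{MainThm}
Assume GCH and let $\kappa$ be supercompact. Let
$\kappa^+\le\lambda^b_1\le\lambda^b_2\le\lambda^b_3\le\lambda^d_3\le\lambda^d_2\le\lambda^d_1$
be regular cardinals, and let $\lambda_c\ge\lambda^d_1$ be a cardinal of cofinality
${>}\kappa$. Then there is a poset that preserves all cofinalities ${\ge}\kappa$, keeps
$\kappa$ strongly inaccessible, and forces
\begin{gather*}
\bfr_\kappa(\in^*)=\lambda^b_1,\qquad
\add(\Mk)=\bfr_\kappa=\lambda^b_2,\qquad
\non(\Mk)=\lambda^b_3,\\
\cov(\Mk)=\lambda^d_3,\qquad
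\cof(\Mk)=\dfr_\kappa=\lambda^d_2,\qquad
\dfr_\kappa(\in^*)=\lambda^d_1,\qquad
2^\kappa=\lambda_c.
\end{gather*}
\end{maintheorem}

\begin{proof}
First force with the preparation $\Lor$ of Section~\ref{SecConstr}. This preserves
cofinalities ${\ge}\kappa$ and GCH above $\kappa$. In the resulting model $V$, define $\nu_j$
as in Lemma~\ref{LemSub}. Theorem~\ref{ThmLeft}, applied with $\mu_n=\nu_{2n-1}$ and
$\lambda=\nu_7$, gives a $(\nu_2,\nu_4,\nu_6,\nu_7)$-layered algebra $\Bor$.

Now force with the complete subalgebra $\Aor$ of $\Bor$ provided by Lemma~\ref{LemSub}. It
preserves cofinalities and adds no bounded subsets of $\kappa$, so $\kappa$ remains
inaccessible. It forces $\bfr_n=\lambda^b_n$, $\dfr_n=\lambda^d_n$ and $2^\kappa=\lambda_c$.
By Fact~\ref{FactChar}, these are the stated equalities.
\end{proof}

For example, the eight values in the diagram can be
$\kappa^+,\kappa^{+2},\dots,\kappa^{+8}$.

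\begin{remark}\label{RemId}
For slaloms with $|\varphi(i)|\le|i|$, the two localization numbers of the final model are
$\kappa^+$ and $2^\kappa$. To see this, fix an enumeration of $2^{<\kappa}$ in order type
$\kappa$, and for $x\in2^\kappa$ let $f_x(i)$ be the index of $x\res i$. The final model is
contained in an extension of $V$ by $\Por$, which has the same cardinals and an ultrapower
embedding $j$ with critical point $\kappa$. If $\varphi$ localizes $f_x$, then
$j(f_x)(\kappa)\in j(\varphi)(\kappa)$. Distinct $x$ give distinct values, and
$|j(\varphi)(\kappa)|\le\kappa$. So each such slalom localizes at most $\kappa$ of the
functions $f_x$.
\end{remark}

\section{Questions}

\begin{question}
Can the higher Cicho\'n diagram have eight different values while $\kappa$ is measurable,
or supercompact?
\end{question}

Our $\kappa$ is measurable after forcing with $\Por$, so it is Mahlo in the final model. But
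the proof gives no reason for the measure to restrict to a measure in the extension by
$\Bor$.

\begin{question}
What is the consistency strength of the conclusion of Main Theorem~\ref{MainThm} when all
the values are different?
\end{question}

Supercompactness was used only to obtain Lemma~\ref{LemMeas}.

\begin{question}
Is there a model with eight different values in which $\cov(\Mk)<\non(\Mk)$? Can the
cardinals of the higher null ideal of \cite{BGS} be added to the constellation of Main
Theorem~\ref{MainThm}, with further distinct values?
\end{question}

\end{document}
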